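\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[Unirationality in families]{Unirationality in families in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that unirationality and uniruledness of smooth projective surfaces
are not constructible conditions, in any characteristic $p>0$.
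This rules out every criterion of Castelnuovo type.
We also construct a family of fivefolds over a curve over $\FF_p$ in which
all closed fibers are unirational, whereas the geometric generic fiber
contains no rational or elliptic curve.
\end{abstract}

\maketitle
\tableofcontents
\renewcommand{\labelenumi}{(\roman{enumi})}

\section*{Introduction}

Let $U$ be an integral scheme of finite type over $\FF_p$, and let $X\ra U$ be a family of varieties.
This paper is concerned with the set of points of $U$ whose geometric fiber is
\emph{unirational}, that is, dominated by a projective space.
For smooth projective surfaces in characteristic zero, Castelnuovo's Criterion reads off
unirationality from the irregularity and the second plurigenus, and the corresponding set is open and closed.
The criterion fails in characteristic $p$, by Zariski's examples \cite{Zariski 1958},
and one would like to have a substitute.

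The classical candidate is supersingularity. Artin \cite{Artin 1974} conjectured that
supersingular K3 surfaces are unirational, and Shioda \cite{Shioda 1977} conjectured the same for all
simply connected surfaces with $\rho=b_2$.
Rational $p$-division points and Frobenius pullbacks of elliptic curves, whose degenerations were
studied by Liedtke and Schr\"oer \cite{Liedtke; Schroeer 2010}, provide test cases: Ito and Liedtke
\cite{Ito; Liedtke 2013} verified the conjectures for elliptic K3 surfaces with a section of order $p^n\geq 3$.
Recently, Zou \cite{Zou 2026} proved Artin's conjecture for Artin invariant at most nine.
The general supersingular K3 surface remains open in odd characteristic, and we do not settle this case.
On the other hand, Church \cite{Church 2025} disproved Shioda's conjecture, by means of
a new obstruction coming from symmetric differentials.

This leaves three basic questions:
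\begin{enumerate}
\item Can one repair the criterion for surfaces by adding further invariants?
\item If a Zariski dense set of fibers is unirational, is the geometric generic fiber unirational?
\item Does this hold at least if \emph{all} closed fibers are unirational?
\end{enumerate}
We shall see that (ii) and (iii) have a negative answer in every characteristic,
and so has (i) as long as the added conditions are constructible in families.

Our first main result deals with surfaces. Fix a power $q>11$ of $p$, and consider the
\'etale coverings of the affine plane
$$
S_{a,b}:\qquad u^p-u=x^{q+1}-y^{q+1},\qquad w^p-w=ax^{q+1}-by^{q+1}.
$$
Compactifying them gives:

\begin{maintheorem}
For every prime $p$ there is a smooth projective family of surfaces over a dense open
subset $U\subset\AA^2_{\FF_p}$, whose geometric fibers are all simply connected with $\rho=b_2$,
so that the following holds. The fiber over a geometric point $(a,b)$ is unirational if
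$$
b=a^{p^n}\quad\text{for some $n\in\ZZ$}.
$$
Otherwise it contains only finitely many rational or elliptic curves, and in particular is not uniruled.
\end{maintheorem}

So the unirational fibers lie over a Zariski dense union of countably many curves.
It follows that no constructible condition characterizes unirational or uniruled surfaces,
not even over $\overline{\FF}_p$. Moreover, the geometric generic fiber satisfies all
constructible necessary conditions for unirationality at once, without being uniruled.
One may compare this with the dense countable unions of rational fibers that Hassett, Pirutka and Tschinkel
\cite{HPT 2018} found in families of complex fourfolds.

Our second main result says that unirationality cannot be tested over finite fields:

\begin{maintheorem}
For every prime $p$ there is a smooth affine family $X\ra U$ of geometrically integral fivefolds
over $U=\Spec\FF_p[a,1/(a^p-a)]$ so that every closed fiber is unirational over its residue field,
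whereas the geometric generic fiber contains no rational or elliptic curve.
\end{maintheorem}

In other words, a variety over the global field $\FF_p(a)$ may have unirational
reduction at all but finitely many places without being geometrically uniruled.
This is a birational statement, so it also applies to any projective model.
We do not know whether the examples admit smooth projective models,
nor whether the dimension can be lowered.

The rational curves in both families are translates of subgroups of a vector group,
much as in Shioda's parametrization of Fermat surfaces \cite{Shioda 1974}.
To exclude rational curves on the surfaces we remove $p$-th powers from each coordinate separately
and then differentiate. This is an explicit, wildly ramified counterpart of Church's descent along
partial Frobenius maps \cite{Church 2025}.
For the fivefolds, such a descent does not suffice. There we regard the coordinates of a
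curve as generators of a module over $\FF_p[T]$, where $T$ acts as Frobenius, and show that a reduced basis
of this module yields an isotropic vector for a system of hermitian forms over $\FF_p(T)$.
The forms are chosen so that every rational curve forces a relation $a^{p^m}=a$ with $m\neq 0$.

\medskip
The paper has six sections.
In Section \ref{affine line} we recognize certain Artin--Schreier coverings as affine lines.
In Section \ref{surfaces} we determine which $S_{a,b}$ contain rational curves,
and in Section \ref{surface family} we deduce the first theorem.
Section \ref{hermitian} attaches coverings of affine space to sesquilinear forms, and shows
that isotropic vectors give unirational parametrizations.
Section \ref{isotropic} goes the opposite way, from curves to isotropic vectors.
In Section \ref{fivefolds} we choose the forms with the help of a quaternion algebra, and prove the second theorem.

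\section{Artin--Schreier coverings of the affine line}
\label{affine line}

Let $B$ be a domain of characteristic $p>0$. For elements $f,g$ of its perfect closure we write
$f\equiv g$ if $f-g=u^p-u$ for some $u$ in the perfect closure.
If $f,g\in B$ then automatically $u\in B$, because $u^{p^e}-u\in B$ for all $e\geq 0$.
In this case the coverings of $\Spec(B)$ given by $u^p-u=f$ and $u^p-u=g$ are isomorphic.
We shall constantly use that $f^p\equiv f$.

All our unirational parametrizations come from the following observation:

\begin{lemma}
\label{line}
Let $E$ be a perfect field of characteristic $p$, and $\lambda_j,\kappa_j\in E$, $1\leq j\leq m$.
If $\lambda_1,\ldots,\lambda_m$ are linearly independent over $\FF_p$, then the curve
$$
u_j^p-u_j=\lambda_js+\kappa_j,\quad 1\leq j\leq m
$$
is isomorphic to $\AA^1_E$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial.
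The first equation eliminates $s=(u_1^p-u_1-\kappa_1)/\lambda_1$. Set $\mu_j=\lambda_j/\lambda_1$.
Up to constants from $E$, the right-hand sides of the other equations become
$$
\mu_j(u_1^p-u_1)\equiv(\mu_j^{1/p}-\mu_j)u_1.
$$
The additive map $\mu\mapsto\mu^{1/p}-\mu$ has kernel $\FF_p$, and $1,\mu_2,\ldots,\mu_m$ are linearly independent.
Hence the $m-1$ new coefficients are linearly independent, and the induction hypothesis applies.
\end{proof}

\section{Rational curves on Artin--Schreier surfaces}
\label{surfaces}

Let $k$ be an algebraically closed field of characteristic $p>0$.
By a \emph{rational or elliptic curve} on a variety over $k$ we mean an integral curve,
possibly singular or affine, whose function field $F$ has genus at most one.
Every dense open subset of a uniruled variety contains a rational curve.

Let us fix notation for such a field $F$. Given a place $P$ with valuation $\nu_P$, we write
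$$
n_P(f)=\max(0,-\nu_P(f))\quad\text{and}\quad\deg(f)=\sum_Pn_P(f).
$$
Both $\deg(f+g)$ and $\deg(fg)$ are at most $\deg(f)+\deg(g)$.
For differentials we use the \emph{logarithmic} valuation $\nu_P(g\,dt/t)=\nu_P(g)$,
where $t$ is a uniformizer at $P$. Thus $\omega$ vanishes to order $\nu_P(\omega)-1$, and $\nu_P(df)\geq -n_P(f)$.
A nonzero differential $df$ has at most $2\deg(f)$ poles. Since the genus is at most one, we get:
\begin{equation}
\label{zeros}
\text{if $df\neq 0$, then $df$ has at most $2\deg(f)$ zeros,}
\end{equation}
counted with multiplicity. Finally, the \emph{level} $\ell(f)$ of a nonconstant $f\in F$
is the largest $m\geq 0$ with $f\in F^{p^m}$. For constants we set $\ell(f)=\infty$.

Now fix a power $q>11$ of $p$. For $a,b\in k\smallsetminus\FF_p$, let $S_{a,b}\subset\AA^4$ be the surface
$$
u^p-u=x^{q+1}-y^{q+1},\qquad w^p-w=ax^{q+1}-by^{q+1}.
$$
It is a $(\ZZ/p\ZZ)^2$-torsor over the $(x,y)$-plane. It is connected, because every nontrivial
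$\FF_p$-linear combination of the right-hand sides has degree $q+1$, which is prime to $p$.

\begin{proposition}
\label{surface unirational}
If $b=a^{p^n}$ for some $n\in\ZZ$, then there is a dominant, purely inseparable rational map $\PP^2\dashrightarrow S_{a,b}$.
\end{proposition}

\begin{proof}
By symmetry we may assume $n\geq 0$. Use the coordinates $x$ and $c=y-x^{p^n}$ on the plane,
and let $E$ be the perfect closure of $k(c)$. For each $e\in k$ we have in $E[x]$
$$
ey^{q+1}\equiv e^{1/p^n}x^{q+1}+\lambda(e)x+ec^{q+1},\qquad
\lambda(e)=\bigl(ec^q+(ec)^{1/q}\bigr)^{1/p^n}.
$$
Apply this with $e=1$ and $e=b$. Since $b^{1/p^n}=a$, the terms $x^{q+1}$ cancel in both equations.
The map $\lambda:k\ra E$ is additive and injective, so $\lambda(1),\lambda(b)$ are linearly independent over $\FF_p$.
By Lemma \ref{line}, the generic fiber of $c:S_{a,b}\ra\AA^1$ becomes an affine line over $E$.
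This gives a purely inseparable extension $k(S_{a,b})\subset E(t)$, and
$k(S_{a,b})$ is contained in $k(c^{1/p^m},t)$ for some $m$.
\end{proof}

The next result provides the converse. We shall need it again in Section \ref{fivefolds}.

\begin{proposition}
\label{levels}
Let $F$ be a function field of genus at most one over $k$, and $a,b\in k$.
Suppose $x,y\in F$ are not both constant and satisfy
$$
x^{q+1}\equiv y^{q+1}\quad\text{and}\quad ax^{q+1}\equiv by^{q+1}.
$$
Then both are nonconstant, and $b=a^{p^n}$ with $n=\ell(y)-\ell(x)$.
\end{proposition}

\begin{proof}
If $x=x_0^p$, the congruences remain valid upon replacing $(x,a)$ by $(x_0,a^{1/p})$, and likewise for $(y,b)$.
So we may assume that each of $x,y$ is either constant or has nonzero differential.
We then have to show that both are nonconstant and $a=b$.

Choose $u,w\in F$ satisfying the equations of $S_{a,b}$. Differentiation gives
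\begin{equation}
\label{differentiated}
x^qdx-y^qdy=-du\quad\text{and}\quad ax^qdx-by^qdy=-dw.
\end{equation}
Set $\lambda_P=\max(n_P(x),n_P(y))$. The pole orders of $u$ and $w$ at $P$ are at most $(q+1)\lambda_P/p$, hence
$$
\nu_P(du),\ \nu_P(dw)\geq-(q+1)\lambda_P/2.
$$
For each $P$ with $\lambda_P>0$, choose $f_P\in\{x,y\}$ with $n_P(f_P)=\lambda_P$.
We claim that $\nu_P(df_P)<(q-1)\lambda_P/2$ for at least one such $P$.
Otherwise each $df_P$ vanishes at $P$ to order at least $(q-3)\lambda_P/2>4\lambda_P$.
But by (\ref{zeros}), the nonzero differentials among $dx,dy$ have altogether at most
$2\deg(x)+2\deg(y)\leq 4\sum\lambda_P$ zeros. This proves the claim.

Take such a place, and assume by symmetry $f_P=x$. Then $\nu_P(x^qdx)<-(q+1)\lambda_P/2$.
Divide (\ref{differentiated}) by $x^qdx$, and set $\rho=y^qdy/(x^qdx)\in F$.
We find that $1-\rho$ and $a-b\rho$ vanish at $P$. Thus $dy\neq0$ and $a=b$.
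\end{proof}

The coordinates $x,y$ are not both constant on any curve in $S_{a,b}$, because the map to the plane is finite.
So the two propositions combine to:

\begin{theorem}
\label{surface criterion}
For $a,b\in k\smallsetminus\FF_p$ the following are equivalent:
\begin{enumerate}
\item We have $b=a^{p^n}$ for some $n\in\ZZ$.
\item There is a dominant, purely inseparable rational map $\PP^2\dashrightarrow S_{a,b}$.
\item The surface $S_{a,b}$ is unirational.
\item The surface $S_{a,b}$ is uniruled.
\item The surface $S_{a,b}$ contains a rational or elliptic curve.
\end{enumerate}
\end{theorem}

\section{The family of surfaces}
\label{surface family}

We now regard $a,b$ as indeterminates. By resolution of singularities for surfaces,
$S_{a,b}$ has a smooth projective compactification over the perfect closure of $\FF_p(a,b)$.
It is already defined over $\FF_p(a^{1/p^e},b^{1/p^e})$ for some $e\geq 0$.
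Rename these roots as $a,b$, and spread out. We obtain a dense open subset
$U\subset\AA^2_{\FF_p}$, on which $a^p-a$ and $b^p-b$ are invertible,
and a smooth projective morphism $Y\ra U$. Its fiber $Y_{a,b}$ over a geometric point $(a,b)$ contains
$S_{a^{p^e},b^{p^e}}$ as a dense open subset.

\begin{theorem}
\label{main surfaces}
All geometric fibers $Y_{a,b}$ are simply connected and have $\rho=b_2$.
If $b=a^{p^n}$ for some $n\in\ZZ$, then $Y_{a,b}$ is unirational.
Otherwise it contains only finitely many rational or elliptic curves.
\end{theorem}

\begin{proof}
The condition $b=a^{p^n}$ does not change if $a,b$ are raised to the power $p^e$.
So the last two assertions follow from Theorem \ref{surface criterion}:
if the condition fails, all rational or elliptic curves lie in the boundary.

Next, consider the curve $C_a$ given by $u^p-u=x^{q+1}$ and $w^p-w=ax^{q+1}$.
Its Jacobian is isogenous to the product of the Jacobians of the $p+1$ intermediate coverings
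of degree $p$ of the $x$-line. Each of these is isomorphic to $u^p-u=x^{q+1}$, hence is a quotient of
the supersingular Hermitian curve $v^q-v=x^{q+1}$.
So $C_a$ is supersingular, compare \cite{GV 1992}. A product of smooth projective supersingular curves
of genera $g,g'$ has $\rho=2+4gg'=b_2$.
Subtracting the coordinates $u,w$ gives a dominant morphism $C_a\times C_b\ra S_{a,b}$,
and $b_2-\rho$ does not increase under dominant rational maps of smooth projective surfaces \cite{Shioda 1974}.
Thus all geometric fibers have $\rho=b_2$.

It remains to treat the fundamental group. If $b=a^{p^n}$, there is a purely inseparable map $\PP^2\dashrightarrow Y_{a,b}$.
A connected \'etale covering of $Y_{a,b}$ pulls back to a connected \'etale covering of the complement
of a finite set in $\PP^2$, and hence is trivial by purity.
So these fibers are simply connected, and they lie over a dense subset of $U$.
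A nontrivial connected \'etale covering of the geometric generic fiber would spread out,
after a dominant base change, to such coverings of all geometric fibers over a dense open subset of $U$.
Therefore the geometric generic fiber is simply connected. The same then holds for all geometric fibers,
because specialization of fundamental groups is surjective (\cite{SGA 1}, Expos\'e X).
\end{proof}

Let us call a property of smooth projective surfaces over algebraically closed fields of characteristic $p$
\emph{constructible} if, for every smooth projective family over a scheme of finite type over $\FF_p$,
the geometric fibers having the property are those lying over some constructible subset.
Examples are given by prescribing or bounding finitely many plurigenera, Hodge numbers or dimensions of spaces of
symmetric differentials, or by prescribing the Newton polygons of crystalline cohomology.

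\begin{corollary}
\label{no criterion}
Suppose a constructible property holds for all simply connected unirational surfaces over $\overline{\FF}_p$.
Then it holds for the geometric generic fiber of $Y\ra U$, and also for some simply connected surface
over $\overline{\FF}_p$ with $\rho=b_2$ that is not uniruled.
In particular, neither unirationality nor uniruledness is constructible.
\end{corollary}

\begin{proof}
The corresponding constructible subset of $U$ contains all closed points of $U$ on the curves $b=a^{p^n}$.
So it is dense, and contains a dense open subset. The latter contains the generic point, and also
a closed point $(a,b)$ with $\FF_p(a)\neq\FF_p(b)$. The fiber over such a point is not uniruled,
by Theorem \ref{main surfaces}.
\end{proof}

\section{Hermitian forms and unirationality}
\label{hermitian}

In this section $k$ is a perfect field of characteristic $p$.
Let $R$ be the ring of skew Laurent polynomials $\sum c_jT^j$ over $k$, with $Tc=c^pT$.
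It acts on every perfect $k$-algebra by $T(f)=f^p$.
It carries the anti-involution $r\mapsto\bar{r}$ that fixes $k$ and sends $T$ to $T^{-1}$.
This is Ore's adjoint for additive polynomials (see \cite{Poonen 1996}), and $f^p\equiv f$ gives
\begin{equation}
\label{adjoint}
r(f)\cdot g\equiv f\cdot\bar{r}(g).
\end{equation}
For a matrix or column vector $C$ over $R$, let $C^*$ be the conjugate transpose.
A square matrix is \emph{hermitian} if $C^*=C$, and a vector $v$ is \emph{isotropic} for $C$ if $v^*Cv=0$.

To each $C=(c_{\alpha\beta})\in\Mat_n(R)$ we attach a polynomial $Q_C\in k[x_1,\ldots,x_n]$, additively in $C$.
A term $cT^j$ in position $(\alpha,\beta)$ contributes $cx_\alpha x_\beta^{p^j}$ if $j\geq 0$,
and $(cx_\alpha)^{p^{-j}}x_\beta$ if $j<0$. Thus
$$
Q_C(x)\equiv\sum_{\alpha,\beta}x_\alpha\cdot c_{\alpha\beta}(x_\beta).
$$
Suppose that $x=y+\sum v_i(f_i)$, where $v_i\in R^n$, and where the $f_i$ and the entries of $y$ lie in some perfect domain over $k$.
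Then (\ref{adjoint}) yields
\begin{equation}
\label{expansion}
Q_C(x)\equiv Q_C(y)+\sum_if_i\cdot\bigl(v_i^*(C+C^*)\bigr)(y)+\sum_{i,j}f_i\cdot(v_i^*Cv_j)(f_j).
\end{equation}

\begin{proposition}
\label{isotropic unirational}
Let $C_1,\ldots,C_m\in\Mat_n(R)$, and let $X\ra\AA^n$ be the \'etale covering
$$
u_j^p-u_j=Q_{C_j}(x),\quad 1\leq j\leq m.
$$
Suppose $v\in R^n$ is isotropic for all $C_j$, and the vectors $(C_j+C_j^*)v$ are linearly independent over $\FF_p$.
Then $X$ is geometrically integral and unirational over $k$.
\end{proposition}

\begin{proof}
Multiplying $v$ from the right by a power of $T$, we may assume that its entries are polynomials in $T$.
Let $E$ be the perfect closure of the rational function field $k(y_1,\ldots,y_n)$, and consider the dominant morphism
$$
\AA^1_E\longrightarrow\AA^n,\quad s\longmapsto y+v(s).
$$
By (\ref{expansion}) we have $Q_{C_j}(y+v(s))\equiv\lambda_js+Q_{C_j}(y)$, with $\lambda_j=(v^*(C_j+C_j^*))(y)$.
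The rows $v^*(C_j+C_j^*)$ are linearly independent over $\FF_p$, and evaluation at $y$ is injective on rows.
So Lemma \ref{line} applies, and the pullback of $X$ to $\AA^1_E$ is again an affine line over $E$.
This pullback dominates each component of the smooth scheme $X$.
Hence $X$ is integral, and its function field embeds into $E(t)$.
Being finitely generated, it lies in the rational function field $k(y_1^{1/p^e},\ldots,y_n^{1/p^e},t)$ for some $e$.
Both assertions follow.
\end{proof}

\section{Rational curves and isotropic vectors}
\label{isotropic}

We return to an algebraically closed field $k$ and a function field $F$ of genus at most one,
with the notation of Section \ref{surfaces}.
Our aim is a converse to Proposition \ref{isotropic unirational}, for forms with entries in the
commutative subring $A=\FF_p[T,T^{-1}]$ of $R$.
Let $L=\FF_p(T)$ be its field of fractions. For $h\in L$ we write $\deg_T(h)$ for the degree and
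$\ord_T(h)$ for the vanishing order at $T=0$, such that $\deg_T(\bar{h})=-\ord_T(h)$.
We set $|h|=p^{\deg_T(h)}$, and $|0|=0$.

The basic estimate is the following. What matters is that its constant does not depend on the functions.

\begin{proposition}
\label{estimate}
Let $f_1,\ldots,f_r\in F$ be functions whose differentials are linearly independent over $\FF_p$.
Suppose $g_1,\ldots,g_r$ and $e_2,\ldots,e_{r+1}$ are elements of $F$ with
$$
\sum_{i=1}^rf_ig_i^{p^l}\equiv e_l,\quad 2\leq l\leq r+1.
$$
If all $f_i$ and $e_l$ have degree at most $D$, then all $g_i$ have degree at most $2rp^rD$.
\end{proposition}

\begin{proof}
For a place $P$, let $\lambda=\lambda_P$ be the largest pole order of the $g_i$,
and $\mu=\mu_P$ the largest pole order of the $f_i$ and $e_l$. Suppose that $\lambda>0$.
Write $\sum f_ig_i^{p^l}-e_l=u_l^p-u_l$. Then $n_P(u_l)\leq p^{l-1}\lambda+\mu$, and differentiation gives
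\begin{equation}
\label{small}
\nu_P\Bigl(\sum_ig_i^{p^l}df_i\Bigr)\geq-p^{l-1}\lambda-\mu.
\end{equation}
Let $W$ be the $\FF_p$-span of the $g_i$. The elements of pole order $<\lambda$ form a proper subspace.
Choose a hyperplane $W'\subset W$ containing it, and some $h\in W\smallsetminus W'$.
Then all elements of $h+W'$ have pole order exactly $\lambda$. Consequently, the additive polynomial
$$
\Pi(Z)=\prod_{g\in W'}(Z-g/h)=\sum_{j=0}^{r-1}\pi_jZ^{p^j}
$$
has coefficients in the local ring $\O_P$, and $\Pi(1)$ is a unit.
Write $g_i\in c_ih+W'$, with $c_i\in\FF_p$ not all zero. Then $\Pi(g_i/h)=c_i\Pi(1)$.
Raising this to the power $p^2$, we get
$$
\Pi(1)^{p^2}\sum_ic_idf_i=\sum_{l=2}^{r+1}\pi_{l-2}^{p^2}\,h^{-p^l}\sum_ig_i^{p^l}df_i.
$$
Since $p^l-p^{l-1}\geq 2$ for $l\geq 2$, inequality (\ref{small}) shows $\nu_P(\sum c_idf_i)\geq 2\lambda-\mu$.
So the nonzero differential $\sum c_idf_i$ has order at least $2\lambda-\mu-1\geq\lambda-\mu$ at $P$.

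The vector $(c_i)$ depends on $P$, but there are only $p^r-1$ possibilities.
By (\ref{zeros}), each of the resulting differentials has at most $2rD$ zeros.
Moreover $\sum\mu_P\leq 2rD$. Summing over all places, we obtain
$\sum\lambda_P\leq 2rD+(p^r-1)2rD=2rp^rD$.
\end{proof}

To apply this, we view $F/k$ as a module over $\FF_p[T]$.
It embeds into $\bigoplus_PF/\O_P$. The latter module is free: if $t$ is a uniformizer at $P$,
a basis of $F/\O_P$ is given by the $ct^{-j}$, where $j>0$ is prime to $p$ and $c$ runs through an $\FF_p$-basis of $k$.
Hence every submodule of $F/k$ is free. Note that $n_P$ and $\deg$ are well-defined on $F/k$.
We need reduced bases, in the spirit of Mahler \cite{Mahler 1941}:

\begin{lemma}
\label{reduced basis}
Each submodule $M\subset F/k$ of finite rank $r\geq 1$ has a basis $f_1,\ldots,f_r$ with
$$
\deg\Bigl(\sum_ih_i(f_i)\Bigr)\geq\frac{1}{pr}\max_i|h_i|\deg(f_i)
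$$
for all $h_1,\ldots,h_r\in\FF_p[T]$.
\end{lemma}

\begin{proof}
We have $\deg(h(f))=|h|\deg(f)$ for $h\in\FF_p[T]$. So $\deg$ extends to a subadditive function on the
$L$-vector space $V=M\otimes L$ that satisfies the same rule for $h\in L$, and is positive on nonzero vectors.
We first replace it by an ultrametric norm.

Let $\O\subset L$ be the discrete valuation ring of all $h$ with $|h|\leq 1$.
For $d\in\ZZ$, let $V_d$ be the $\O$-module generated by the vectors of degree at most $p^d$.
An $\O$-module generated by finitely many such vectors is free of rank at most $r$, so by the Nakayama Lemma
it is generated by at most $r$ of them. Hence all elements of $V_d$ have degree at most $rp^d$.
For $f\neq0$ let $\|f\|$ be the smallest $p^d$ with $f\in V_d$.
Since $TV_d=V_{d+1}$, this is an ultrametric norm with $\|hf\|=|h|\cdot\|f\|$, and
\begin{equation}
\label{comparison}
\deg(f)/r\leq\|f\|\leq p\deg(f).
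\end{equation}
The norms of nonzero elements of $M$ are powers of $p$, and are at least $1/r$.
So there is a basis of $M$ for which $\prod\|f_i\|$ is minimal.

We claim that $\|\sum h_if_i\|=\max|h_i|\cdot\|f_i\|$. Suppose the left-hand side is smaller.
Let $I$ be the set of indices where the maximum is attained, and $c_iT^{d_i}$ be the leading term of $h_i$ for $i\in I$.
Choose $j\in I$ with $d_j$ minimal. Then $\sum_{i\in I}c_iT^{d_i-d_j}f_i$ has norm smaller than $\|f_j\|$,
and may replace $f_j$ in the basis. This contradicts minimality.
The lemma follows from the claim and (\ref{comparison}).
\end{proof}

\begin{theorem}
\label{curve isotropic}
Let $n,N\geq 1$ be integers with $p^N>12n^4p^{2n+1}$, and suppose $x\in F^n$ has a nonconstant entry.
Then there are vectors $v_i=(v_{i1},\ldots,v_{in})\in\FF_p[T]^n$, $1\leq i\leq r$, with $v_1\neq 0$
and the following properties:
\begin{enumerate}
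\item
We have $\ell(x_\alpha)=\min_i\ord_T(v_{i\alpha})$ for $1\leq\alpha\leq n$.
\item
If $H\in\Mat_n(A)$ is hermitian and $Q_{T^eH}(x)\equiv 0$ for $N+2\leq e\leq N+n+1$,
then $\deg_T(v_i^*Hv_1)<0$ for all $i$, and $v_1$ is isotropic for $H$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M\subset F/k$ consist of all $f$ so that some $T^m(f)$ lies in the submodule generated by $x_1,\ldots,x_n$.
It has rank $1\leq r\leq n$. Choose a basis as in Lemma \ref{reduced basis}, represented by $f_1,\ldots,f_r\in F$,
and numbered so that $D=\deg(f_1)$ is the largest degree. Write
$$
x=y+\sum_iv_i(f_i),\quad y\in k^n,\quad v_i\in\FF_p[T]^n.
$$
No $v_i$ is zero, because the $x_\alpha$ generate a submodule of rank $r$.
By construction, a function whose class lies in $M$ is a $p^m$-th power in $F$ if and only if its class lies in $T^mM$.
This proves (i). It also shows that the $df_i$ are linearly independent over $\FF_p$.

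Now let $H$ be as in (ii), and set $h_{ij}=v_i^*Hv_j\in A$, such that $h_{ji}=\bar{h}_{ij}$.
For a Laurent polynomial $h$, write $[h]_{\geq0}$ and $[h]_{>0}$ for the sum of its terms of nonnegative
and positive degree. We expand $Q_{T^eH}(x)$ by (\ref{expansion}), and use (\ref{adjoint}) to move the
negative powers of $T$ to the other factor. Since constants are congruent to zero, this gives
\begin{equation}
\label{relation}
\sum_{i,j}f_i\cdot\bigl([T^eh_{ij}]_{\geq0}+[T^{-e}h_{ij}]_{>0}\bigr)(f_j)+\sum_i\kappa_{ie}f_i\equiv 0
\end{equation}
for certain $\kappa_{ie}\in k$. Define
$$
G_{ij}=[T^Nh_{ij}]_{\geq0},\qquad g_i=\sum_jG_{ij}(f_j),\qquad B=\max_{i,j}|G_{ij}|\deg(f_j).
$$
Let $e=N+l$ with $2\leq l\leq r+1$. Then $[T^eh_{ij}]_{\geq0}$ differs from $T^lG_{ij}$ by a polynomial
of degree at most $r$. Moreover, $[T^{-e}h_{ij}]_{>0}$ is zero or has degree at most $\deg_T(G_{ij})-2N$.
So (\ref{relation}) takes the form $\sum f_ig_i^{p^l}\equiv e_l$, where $e_l\in F$ satisfies
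$$
\deg(e_l)\leq r^2(D+p^rD+p^{-2N}B)+rD\leq 3r^2p^r(D+p^{-2N}B).
$$
Lemma \ref{reduced basis} and Proposition \ref{estimate} now yield
$$
B\leq pr\max_i\deg(g_i)\leq c\,(D+p^{-2N}B),\qquad c=6n^4p^{2n+1}.
$$
By assumption $2c<p^N$, and therefore $B\leq 2cD<p^ND$.

If some $h_{i1}$ had degree $\geq 0$, then $|G_{i1}|\geq p^N$ and thus $B\geq p^ND$, a contradiction.
So all $h_{i1}$ have negative degree. For $h_{11}=\bar{h}_{11}$ this is only possible if $h_{11}=0$.
\end{proof}

The levels of the coordinates depend on all the vectors $v_i$, of which only $v_1$ is known to be isotropic.
In the following situation, however, $v_1$ alone determines a difference of levels:

\begin{corollary}
\label{level difference}
In Theorem \ref{curve isotropic}, write $v_1=(z_1,\ldots,z_n)$. Suppose that $z_1,z_2\neq0$,
and that the diagonal matrix $H$ with entries $1,-1,0,\ldots,0$ satisfies the assumption in {\rm (ii)}.
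Then $x_1,x_2$ are nonconstant, and
$$
\ell(x_2)-\ell(x_1)=\deg_T(z_2)-\deg_T(z_1).
$$
\end{corollary}

\begin{proof}
For $\alpha=1,2$ we have $\ell(x_\alpha)\leq\ord_T(z_\alpha)\leq\deg_T(z_\alpha)$. So $x_\alpha$ is nonconstant, and the number
$$
d_\alpha=\max_i\deg_T(\bar{v}_{i\alpha}z_\alpha)=\deg_T(z_\alpha)-\ell(x_\alpha)
$$
is nonnegative. On the other hand, $v_i^*Hv_1=\bar{v}_{i1}z_1-\bar{v}_{i2}z_2$ has negative degree.
So for each $i$, the two summands have the same terms of nonnegative degree. It follows that $d_1=d_2$.
\end{proof}

\section{The family of fivefolds}
\label{fivefolds}

The surface $S_{a,a}$ is covered by rational curves lying over the translates of $y=x^{p^m}$, for every $m$ with $a^{p^m}=a$.
If $a$ is transcendental, only $m=0$ is available. We now add three variables and further equations that exclude
$m=0$, but admit all large multiples of four. The device is that reduced traces and norms in a quaternion algebra
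are constrained at the ramified places and nowhere else. It was used in a different context by Poonen \cite{Poonen 2009}.

Set $\theta=T+T^{-1}$, such that $K=\FF_p(\theta)$ is the fixed field of the involution on $L=\FF_p(T)$.
On $K$, the degree in $\theta$ coincides with $\deg_T$.
Let $\Delta$ be the quaternion division algebra over $K$ ramified precisely at the places $\theta=0$ and $\theta=\infty$.
A separable quadratic extension of $K$ embeds into $\Delta$ if and only if it is split at neither of them.
These facts hold in all characteristics, see \cite{Vigneras 1980}, Chapter III, \S3.

Choose $\epsilon_1\in\Delta$ with $\Trd(\epsilon_1)=\theta$, and a basis $\epsilon_3,\epsilon_4,\epsilon_5$
for the elements of reduced trace zero. Set $J=\{1,3,4,5\}$, and write
$$
\Nrd\Bigl(\sum_{\alpha\in J}z_\alpha\epsilon_\alpha\Bigr)=\sum_{\alpha\leq\beta}n_{\alpha\beta}z_\alpha z_\beta,
\qquad z_\alpha\in K.
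$$
The element $\eta=T/\theta$ satisfies $\eta+\bar{\eta}=1$. So this quadratic form is the restriction of the hermitian form
$$
\Phi(z)=\sum_\alpha n_{\alpha\alpha}\bar{z}_\alpha z_\alpha+
\sum_{\alpha<\beta}n_{\alpha\beta}(\eta\bar{z}_\alpha z_\beta+\bar{\eta}\bar{z}_\beta z_\alpha),
$$
where the indices run through $J$. We define hermitian matrices $H_1,\ldots,H_8\in\Mat_5(A)$ by the following table:
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{|l|l|}
\hline
\text{matrix $H$} & \text{form $z^*Hz$}\\
\hline
H_1 & \bar{z}_1z_1-\bar{z}_2z_2\\
\hline
H_2 & \gamma\cdot\bigl(\Phi(z)-\theta(\bar{z}_1z_2+\bar{z}_2z_1-\bar{z}_1z_1)\bigr)\\
\hline
H_3,\ldots,H_8 & (T-T^{-1})(\bar{z}_\alpha z_\beta-\bar{z}_\beta z_\alpha),\quad\text{$\alpha<\beta$ in $J$}\\
\hline
\end{array}
$$
Here $\gamma\in\FF_p[\theta]$ is a nonzero element that clears denominators.
The eight matrices are linearly independent over $K$. Indeed, only $H_1$ has a nonzero entry in position $(2,2)$,
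only $H_2$ has one in position $(1,2)$, and the other six have disjoint supports.

\begin{proposition}
\label{quaternion}
The common isotropic vectors $z\in L^5$ of $H_1,\ldots,H_8$ have the following properties:
\begin{enumerate}
\item
If $z\neq 0$, then $z_1,z_2\neq 0$ and $\deg_T(z_1)\neq\deg_T(z_2)$.
\item
For each $d\geq 1$, those of the form $z=(1,T^m,z_3,z_4,z_5)$ with $d\mid m$
are not contained in a finite union of hyperplanes of $L^5$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with (i). The forms $H_3,\ldots,H_8$ say that the ratios of the $z_\alpha$, $\alpha\in J$ lie in $K$.
After scaling, we may assume that these $z_\alpha$ lie in $K$. Set $\xi=\sum_{\alpha\in J}z_\alpha\epsilon_\alpha\in\Delta$.
If $z_1=0$, then $H_1$ gives $z_2=0$ and $H_2$ gives $\Nrd(\xi)=0$, whence $z=0$.
So we may assume $z_1=1$. The conditions imposed by $H_1$ and $H_2$ now mean that $\bar{z}_2z_2=1$,
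and that $\xi$ has reduced characteristic polynomial
\begin{equation}
\label{charpoly}
Z^2-\theta Z+\theta(z_2+\bar{z}_2-1).
\end{equation}
In particular $z_2\neq0$. Suppose that $\deg_T(z_2)=0$. Then $\bar{z}_2=1/z_2$ has degree zero as well,
so the constant term of (\ref{charpoly}) has degree at most one.
Substitute $Z=\theta Z'$ and divide by $\theta^2$. The resulting polynomial reduces to $Z'^2-Z'$ at the place $\infty$.
By Hensel's Lemma, (\ref{charpoly}) has two distinct roots in the completion $K_\infty$.
Since $\Delta\otimes K_\infty$ is a division algebra, $\xi$ equals one of them.
But the reduced characteristic polynomial of a scalar has a double root, a contradiction.

We come to (ii). Let $m>0$ be a multiple of $4d$, and take $z_2=T^m$.
Then $T^m+T^{-m}\in\FF_p[\theta]$ has degree $m$. Its value at $\theta=0$ is $2$, because $\theta=0$ implies $T^4=1$.
So (\ref{charpoly}) is an Eisenstein polynomial at $\theta=0$.
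Its constant term has odd degree $m+1>2$, so its Newton polygon at $\infty$ consists of one segment with nonintegral slope.
Hence (\ref{charpoly}) is irreducible at both ramified places, and it is separable because its linear term is nonzero.
It is therefore the reduced characteristic polynomial of some $\xi\in\Delta$.

Each conjugate of $\xi$ has reduced trace $\theta$, and so equals
$\epsilon_1+z_3\epsilon_3+z_4\epsilon_4+z_5\epsilon_5$ for some $z_3,z_4,z_5\in K$.
It gives a common isotropic vector $(1,T^m,z_3,z_4,z_5)$.
Over an algebraic closure of $K$, the conjugacy class of $\xi$ is an irreducible quadric surface in the affine $3$-space
of matrices with trace $\theta$. The $\Delta^\times$-conjugates are Zariski dense in it,
because $\Delta^\times$ is Zariski dense in the matrix algebra.
So for fixed $m$, the triples $(z_3,z_4,z_5)$ obtained in this way do not lie on finitely many affine planes.

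Now let finitely many nonzero linear forms on $L^5$ be given.
Choose $m$ so that those involving only $z_1,z_2$ do not vanish at $(1,T^m)$.
Then choose the conjugate of $\xi$ so that the others do not vanish at $z$.
\end{proof}

For $n=5$ we may take $N=24$ in Theorem \ref{curve isotropic}, because $12\cdot 5^4<2^{13}$.
Set $q=p^{26}$ and $U=\Spec\FF_p[a,1/(a^p-a)]$. We define $X\ra\AA^5_U$ as the finite \'etale covering
\begin{align*}
u_{ie}^p-u_{ie}&=Q_{T^eH_i}(x_1,\ldots,x_5),\qquad 1\leq i\leq 8,\quad 26\leq e\leq 30,\\
w^p-w&=a(x_1^{q+1}-x_2^{q+1}).
\end{align*}
Then $X\ra U$ is smooth and affine of relative dimension five. The parameter occurs only in the last equation,
whose right-hand side is $Q_C$ for $C=aT^{26}H_1$.

\begin{theorem}
\label{main fivefolds}
All fibers of $X\ra U$ are geometrically integral. Moreover:
\begin{enumerate}
\item
If $a\in\overline{\FF}_p\smallsetminus\FF_p$, then the fiber $X_a$ is unirational over $\FF_p(a)$.
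\item
If $k$ is algebraically closed and $a\in k$ is transcendental over $\FF_p$,
then the fiber $X_a$ over $k$ contains no rational or elliptic curve.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), let $d$ be the degree of $k=\FF_p(a)$ over $\FF_p$. We verify the assumptions of
Proposition \ref{isotropic unirational} for the $41$ matrices $T^eH_i$ and $aT^{26}H_1$.

Let $C$ be a nontrivial $\FF_p$-linear combination of them. We first check that $C+C^*\neq 0$.
If $aT^{26}H_1$ occurs in $C$, then the coefficient of $T^{26}$ in position $(1,1)$ of $C+C^*$ does not lie in $\FF_p$.
Otherwise $C+C^*=\sum c_{ie}(T^e+T^{-e})H_i$, and this is nonzero because the $H_i$ are linearly independent over $K$.
Now $R$ is a free right $A$-module, with basis given by any $\FF_p$-basis of $k$.
Expanding a nonzero row of $C+C^*$ in this basis, we see that the vectors $v\in A^5$ with $(C+C^*)v=0$
lie in a hyperplane of $L^5$.

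There are only finitely many $C$. So Proposition \ref{quaternion} provides a common isotropic vector
$z=(1,T^m,z_3,z_4,z_5)$ of the $H_i$, with $d\mid m$, that lies on none of these hyperplanes.
Choose a nonzero $\delta\in A$ with $v=z\delta\in A^5$. Then $v$ is isotropic for all $T^eH_i$.
Since $a^{p^m}=a$, the element $T^m$ commutes with $a$, and therefore
$$
v^*(aT^{26}H_1)v=\bar{\delta}\,(aT^{26}-T^{-m}aT^{26}T^m)\,\delta=0.
$$
By the choice of $z$ we have $(C+C^*)v\neq0$ for all $C$, which is the required linear independence.
Thus $X_a$ is geometrically integral and unirational over $\FF_p(a)$.
Geometric integrality is a constructible condition (\cite{EGA IV}, Th\'eor\`eme 9.7.7),
so it also holds for the generic fiber.

For (ii), suppose $X_a$ contains a rational or elliptic curve, with function field $F$.
Since $X_a\ra\AA^5$ is finite, the resulting vector $x\in F^5$ has a nonconstant entry.
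It satisfies $Q_{T^eH_i}(x)\equiv 0$ for all $i$ and $26\leq e\leq 30$.
So the vector $z=v_1$ from Theorem \ref{curve isotropic} is a nonzero common isotropic vector of $H_1,\ldots,H_8$.
By Proposition \ref{quaternion}, the entries $z_1,z_2$ are nonzero and have different degrees.
Corollary \ref{level difference}, applied to $H_1$, tells us that $x_1,x_2$ are nonconstant and
$$
m=\ell(x_2)-\ell(x_1)\neq 0.
$$
On the other hand, the equations for $u_{1,26}$ and $w$ give
$$
x_1^{q+1}\equiv x_2^{q+1}\quad\text{and}\quad ax_1^{q+1}\equiv ax_2^{q+1}.
$$
Proposition \ref{levels} now yields $a=a^{p^m}$. This contradicts the transcendence of $a$.
\end{proof}

\end{document}
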